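\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[framemethod=tikz]{mdframed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theoremRinner}{Theorem~\ref{\repthmref}}
\newenvironment{theoremR}[1]
  {\def\repthmref{#1}\begin{theoremRinner}[restated]}{\end{theoremRinner}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\miss}{\mathrm{miss}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\QP}{\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})}

\begin{document}
\title{Broadcast Completion Time in Wired Networks:\\ A Polylogarithmic Network Coding Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
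\maketitle

\begin{abstract}
The \emph{completion time} of a broadcast is the number of rounds it takes until $k$ messages, initially held by one source, are known to every node of a network.

In an undirected wired network, coding does not improve the long-run rate of a broadcast by more than a constant factor. Its effect on the completion time is less understood. Emdin, Guerraoui and Paramonov recently placed the worst-case ratio between the best routing time and the best coding time, the \emph{network coding gap}, between $3/2$ and $O(\log n)$. These bounds leave open whether the gap is a constant.

We show that it is not. There are simple unit-capacity networks with $n$ nodes on which an algorithm that only takes XORs of packets is faster than every routing algorithm by a factor of $\Omega(\sqrt{\log n})$. The gap is therefore $(\log n)^{\Theta(1)}$. The construction also yields two hardness results in network design. Minimum-weight spanning trees of bounded depth or diameter admit no bicriteria approximation with both factors constant, unless $\mathrm{P}=\mathrm{NP}$. The Cost-Distance problem, and hence single-sink non-uniform buy-at-bulk, admits no $O(\log^{1/2-\epsilon}n)$-approximation unless $\QP$. The best earlier hardness that we know for it is $\Omega(\log\log n)$.
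\end{abstract}

\section{Introduction}

\emph{Broadcasting} a collection of messages from one node to all others is a basic task in any communication network. An algorithm for it can \emph{route}, which means that it forwards each message unchanged, or it can use \emph{network coding}~\cite{ACLY}, which means that it may send arbitrary functions of what it has received.

Most comparisons of the two concern throughput, where the number of messages tends to infinity and the network stays fixed. For broadcast in undirected wired networks this comparison is well understood. Routing along a packing of spanning trees is optimal if each direction of an edge has its own capacity~\cite{Edmonds}, and it is within a factor of two of optimal if the directions share it~\cite{LLL}.

The trees of such a packing can be very deep, and throughput does not see their depth. The \emph{completion time} for a given number of messages does. A fast routing algorithm needs trees that are shallow and that also spread their load evenly. A coding algorithm needs only that each node, considered separately, has many short paths from the source. Is the first requirement really harder to meet than the second? Or can every coding algorithm for broadcast be replaced by a routing algorithm that is slower by only a constant factor?

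We show that routing can be slower by a factor of $\Omega(\sqrt{\log n})$. We use the method by which Alon, Ghaffari, Haeupler and Khabbazian~\cite{AGHK} bounded the throughput of routing in radio networks. They charge each message for its share of the channel, keep only a cheapest message, and show that a randomly drawn set of receivers defeats every cheap schedule for that one message. In a wired network, a receiver that was missed can be served a little later by a receiver that was not. Our main new step is a construction in which many such repairs must take place one after another. This step is a statement about light and shallow subgraphs, and so it also gives our hardness results.

\subsection{Related Work}
We group earlier work under three headings: gaps for throughput, gaps for completion time, and the design of trees that are both light and shallow.

\paragraph{Coding Gaps for Throughput:} Agarwal and Charikar~\cite{AC} identified the coding gap of multicast with the integrality gap of a Steiner tree relaxation. For directed networks, they obtained a polylogarithmic gap from the group Steiner instances of Halperin, Kortsarz, Krauthgamer, Srinivasan and Wang~\cite{HKKSW}, whose groups are random subtrees of a tree. Our gadget is a constant-degree variant of those instances. For radio networks, Alon et al.~\cite{AGHK} found a family with a gap of $\Theta(\log\log n)$. Our Lemma~\ref{lem:charge} is the wired form of their passage from a routing schedule to a \emph{solitude transmission schedule}.

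\paragraph{Coding Gaps for Completion Time:} Haeupler, Wajc and Zuzic~\cite{HWZ} studied the completion time of multiple unicasts and proved upper and lower bounds on the gap that are polylogarithmic in the number of sessions. For broadcast, Emdin, Guerraoui and Paramonov~\cite{EGP} proved that the gap is at most $O(\log n)$ and at least $3/2$. Theirs is the work closest to ours, and we know of no larger lower bound.

\paragraph{Light and Shallow Trees:} Marathe et al.~\cite{Marathe} gave an $(O(\log n),O(\log n))$ bicriteria approximation for the lightest spanning tree of bounded diameter. The hardness results that we know allow the depth bound to be exceeded only by a small constant factor. In particular, Hershkowitz and Huang~\cite{HH} proved $\log^{2-\epsilon}n$ hardness for the weight when this factor is below $2$. A single stage of our construction resembles their reduction. For Cost-Distance, Meyerson, Munagala and Plotkin~\cite{MMP} gave a logarithmic approximation, and Chuzhoy, Gupta, Naor and Sinha~\cite{CGNS} proved $\Omega(\log\log n)$ hardness with a different multi-level construction. Andrews~\cite{Andrews} proved polylogarithmic hardness for buy-at-bulk with many source--sink pairs.

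\section{Setup}\label{sec:setup}

\subsection{Model}
A network is a simple connected undirected graph $G$ with $n$ nodes, known to all of them. Time proceeds in synchronous rounds. In each round, a node can send one packet of $B$ bits over each of its edges, and it may use different packets on different edges. Our results hold for every $B\ge 1$. Appendix~\ref{app:setup} treats two common variants of the model. We write $\log$ for the logarithm to base $2$.

\subsection{Problem Statement}

\paragraph{Broadcast Problem:} An instance $(G,s,k)$ consists of a network, a source node $s$, and a number $k$. The source holds $k$ messages of $B$ bits each, and every node has to learn all of them.

\paragraph{Routing and Network Coding Algorithms:} In a routing algorithm, every packet is one of the messages, and a node other than $s$ can send a message only after receiving it. In a network coding algorithm, a packet can be any function of what its sender knows.

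\paragraph{Completion Time:} Let $T^{R}(G,s,k)$ and $T^{NC}(G,s,k)$ be the least numbers of rounds in which algorithms of the two kinds solve the instance. The network coding gap of the instance is $T^R/T^{NC}$.

\paragraph{Tree Problems:} Both of the following problems are posed on an undirected graph with nonnegative edge weights $w$ and a root $\rho$.

In the \emph{bounded-depth spanning tree} problem we are given a bound $D$, and we seek a lightest spanning tree of depth at most $D$. An \emph{$(\alpha,\beta)$-approximation} returns a spanning tree of depth at most $\alpha D$ and of weight at most $\beta$ times that optimum. The \emph{bounded-diameter} problem is defined in the same way.

In \emph{Cost-Distance} we are given terminals $t$ with demands $\lambda_t$, and we seek a tree $F$ that connects them to $\rho$ and minimizes $w(F)+\sum_t\lambda_t\,\dist_F(\rho,t)$. This is the case of single-sink buy-at-bulk in which each edge has its own fixed cost and its own cost per unit of flow.

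These problems are often stated with arbitrary edge lengths. All edges in this paper have length one, which only makes the hardness results stronger.

\subsection{Broadcast on Blueprints}
It is convenient to design networks with edges of different capacities. We now explain how to turn such a design into a network of our model.

\paragraph{Blueprints:} A \emph{blueprint} is a connected graph with a root $\rho$ and an integer parameter $K$. Each edge $e$ is either \emph{wide}, or \emph{narrow} with a capacity $\kappa(e)\in\{1,\dots,K\}$. The network of the blueprint has a clique $C_v$ of $K$ nodes for each vertex $v$. A wide edge $vv'$ becomes the complete bipartite graph between $C_v$ and $C_{v'}$. A narrow edge $e=vv'$ becomes a matching of $\kappa(e)$ edges between them. The source is one more node, adjacent to all of $C_\rho$. To adjust the number of nodes, we may add \emph{spare} nodes, each adjacent exactly to $C_\rho$.

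\begin{lemma}\label{lem:transfer}
Let $e=vv'$ be an edge of a blueprint, and suppose that all nodes of $C_v$ know the same list of packets. If $e$ is wide and the list has at most $K$ packets, then all nodes of $C_{v'}$ can learn it in one round. If $e$ is narrow and the list has at most $\kappa(e)$ packets, then they can learn it in two rounds.
\end{lemma}
\begin{proof}
For a wide edge, the $j$th node of $C_v$ sends the $j$th packet to all of $C_{v'}$. For a narrow edge, the $j$th packet crosses the $j$th matching edge, and its recipient then sends it to the rest of $C_{v'}$.
\end{proof}

\section{Overview and Our Results}
We first describe the known ingredients and explain why they give only a constant gap on their own. We then state our results.

\subsection{Background}

\paragraph{Where Coding Helps:} Suppose that a node splits its data into halves $X'$ and $X''$ and gives $X'$, $X''$ and $X'\oplus X''$ to its three children. Any two children together determine the data. Repeat this down a ternary tree of height $m$, halving the capacity at each level. Then every complete binary subtree has a group of leaves that determines the data at the root. A routed message, in contrast, reaches a group only if it reaches one particular leaf of it. As in~\cite{HKKSW}, reaching most of a random family of groups costs $\Omega(m)$ times the capacity that is available per message.

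\paragraph{Where Routing Recovers:} To make use of a group, we attach a receiver to its leaves. The edges are undirected, so a message can travel to one receiver, return into the tree at another leaf, and go on to a receiver that it had missed. Making the receivers' edges long does not help much, since coding has to cross them as well. Such a repair costs routing only a constant factor in time.

\subsection{Our Results}
We force repairs to happen in sequence. At each leaf of each group we hang a separate copy of the whole tree, and we continue in this way for $H$ stages. Copies that belong to the same sequence of groups are connected to a common receiver, by paths that are as long as all the stages together. Coding crosses such a path only twice, once to collect the data and once to distribute it. A cheap routed message misses a typical group at a constant fraction of the stages. Each miss costs it one more crossing, and it delays everything below that group. The network has $2^{O(mH)}$ nodes and a gap of $\Omega(\min\{m,H\})$. Taking $H=m$ gives our main result.

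\begin{theorem}\label{thm:gap}
For every sufficiently large $n$, there is a broadcast instance on $n$ nodes whose network coding gap is $\Omega(\sqrt{\log n})$. The coding algorithm only forwards packets and takes XORs of them.
\end{theorem}

With the upper bound of~\cite{EGP}, the worst-case gap is thus $(\log n)^{\Theta(1)}$. We do not determine the exponent, which lies between $1/2$ and $1$.

The argument that repairs add up does not depend on which tree and groups we start from. Starting from a computationally hard instance gives the following two results.

\begin{theorem}\label{thm:bicriteria}
The following hold for both the bounded-depth and the bounded-diameter spanning tree problem.
\begin{itemize}
\item[(a)] Unless $\mathrm{P}=\mathrm{NP}$, there is no polynomial-time $(\alpha,\beta)$-approximation for any constants $\alpha,\beta$.
\item[(b)] Let $a,b\ge0$ be constants with $a+b<1$. Unless $\QP$, there is no polynomial-time $(O(\log^a n),O(\log^b n))$-approximation.
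\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:costdist}
Let $\epsilon>0$. Unless $\QP$, there is no polynomial-time $O(\log^{1/2-\epsilon}n)$-approximation for Cost-Distance.
\end{theorem}

The proof of Theorem~\ref{thm:gap} is self-contained. The other two theorems use known hardness results for set cover and group Steiner tree, which we state in Section~\ref{subsec:hardness}.

\section{Network Coding}\label{sec:NC}
In this section we define our networks and give a fast coding algorithm for them.

\paragraph{Gadgets:} A \emph{gadget} consists of a rooted tree $Y$ of height at least one, nonnegative edge weights $w$, and nonempty \emph{groups} $\Lambda_1,\dots,\Lambda_N\subseteq V(Y)$, which need not be distinct. A \emph{rooted subtree} is a subtree $S$ of $Y$ that contains the root. It \emph{hits} a group if it contains a vertex of that group. We write $\miss(S)$ for the fraction of the $N$ groups that it does not hit.

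A \emph{word} is a finite sequence over $\{1,\dots,N\}$. The length of a word $u$ is $|u|$, and $u\omega$ is $u$ followed by the letter $\omega$.

\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20]
\begin{definition}\label{def:cascade}
Given a gadget and an integer $H\ge1$, let $h=H\cdot(\mathrm{height}(Y)+1)$. The \textbf{cascade} with $H$ stages is the following weighted graph.
\begin{enumerate}
\item Start with one copy of $Y$, whose word is empty and whose root is $\rho$. For every copy with a word $u$ of length less than $H$, every letter $\omega$, and every vertex $v\in\Lambda_\omega$ of that copy, create a new copy with word $u\omega$. Join its root to $v$ by an edge, called a \emph{link}. A copy whose word has length $H$ consists of its root only. The copies and links form a tree $\calT$ of depth at most $h$.
\item For every word $u$ with $|u|\le H$, add a \emph{hub} $z_u$. Join it to each vertex of each copy with word $u$ by a separate path of $h$ edges, called a \emph{detour}. The hub and all vertices of these detours are also given the word $u$. The hub is \emph{final} if $|u|=H$.
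\item In a copy with word $u$, the edge corresponding to $e\in E(Y)$ has weight $w(e)/N^{|u|}$. Links and detour edges have weight zero.
\end{enumerate}
\end{definition}
\end{mdframed}

\paragraph{Ternary Gadgets:} Let $Y$ be the complete ternary tree of height $m$, and give weight $(2/3)^i$ to each edge whose lower end has depth $i$. Choose two of the three children of every internal vertex. The $2^m$ leaves that can be reached from the root through chosen children form a \emph{binary group}. A \emph{ternary gadget of height $m$} is this weighted tree with any list of binary groups.

\paragraph{The Broadcast Instance:} Given a ternary gadget of height $m$, take its cascade with $H=m$ stages, so that $h=m(m+1)$. Make it a blueprint with $K=2^{m^2}$ as follows. Links and detour edges are wide. Edges inside copies are narrow, and in a copy with word $u$, an edge whose lower end has depth $i$ in that copy has capacity $K/2^{m|u|+i}$. The \emph{instance of the gadget} is the network of this blueprint, with any number of spare nodes and with $k=hK$ messages.

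\begin{theorem}\label{thm:NC}
The instance of any ternary gadget satisfies $T^{NC}\le 6h$, by an algorithm that only forwards packets and takes XORs of them.
\end{theorem}
\begin{proof}
Split the messages into $h$ batches of $K$ messages. We say that a vertex $v$ of the blueprint holds a list if every node of $C_v$ knows it. One batch is broadcast as follows, with all transfers between cliques made as in Lemma~\ref{lem:transfer}.

\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20]
\begin{enumerate}
\item The source sends one message to each node of $C_\rho$, and these nodes exchange them. The \emph{block} of $\rho$ is the whole batch.
\item Blocks move down $\calT$. An internal vertex of a copy splits its block into halves $X',X''$, and its three children receive the blocks $X'$, $X''$ and $X'\oplus X''$. Over a link, the block is passed on unchanged.
\item The root of each copy sends its block along its detour to its hub.
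\item Each hub decodes the batch and sends it along all of its detours.
\end{enumerate}
\end{mdframed}

A vertex at depth $i$ of a copy with word $u$ has a block of $K/2^{m|u|+i}$ packets. This is the capacity of the narrow edge above it when $i\ge1$, and it is always at most $K$. So all transfers are possible. The four steps take at most $2$, $2h$, $h$ and $h$ rounds. The spare nodes receive the batch from $C_\rho$ in the round after step 1.

We check that the hubs can decode. The blocks of any two children determine the block of their parent by XORs. Hence, in any copy, the blocks of the leaves in a binary group $\Lambda_\omega$ determine the block of the root. If this copy has word $u$, then those blocks are passed to roots of copies with word $u\omega$. By induction on the length of a word, the blocks at the roots of all copies with that word determine the batch. These are the blocks that its hub receives. Every vertex of the blueprint lies on a detour, so after step 4 every vertex holds the batch.

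For one batch, each edge of the network is used at most once in each direction, at a time that is the same for all batches relative to their start. We can therefore start one batch in each of the first $h$ rounds without conflicts. The total time is at most $(h-1)+(4h+2)\le 6h$.
\end{proof}

\section{Routing}\label{sec:routing}
In Section~\ref{subsec:solitude} we reduce a routing algorithm to the subgraph used by one message, and that subgraph to a rooted subtree of the gadget. In Section~\ref{subsec:gap} we find a gadget in which light subtrees miss many groups, and we deduce the coding gap. In Section~\ref{subsec:hardness} we prove the hardness results.

\subsection{Solitude Subgraphs}\label{subsec:solitude}
Following~\cite{AGHK}, we look at one message alone. The other messages enter the argument only through the capacity that they consume.

\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20]
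\begin{definition}
Fix a routing algorithm on the network of a blueprint. The \textbf{solitude subgraph} $F_\mu$ of a message $\mu$ has all vertices of the blueprint. It contains the edge $vv'$ if $\mu$ is ever sent between $C_v$ and $C_{v'}$, in either direction.
\end{definition}
\end{mdframed}

First, a fast routing algorithm has a solitude subgraph that is both shallow and light.

\begin{lemma}\label{lem:charge}
Let $w$ be nonnegative edge weights on a blueprint that vanish on wide edges. If a routing algorithm broadcasts $k$ messages in $T$ rounds, then some solitude subgraph $F$ has all vertices within distance $T$ of $\rho$ and satisfies
\[
w(F)\le\frac{2T}{k}\sum_{e\text{ narrow}}w(e)\kappa(e).
\]
\end{lemma}
\begin{proof}
Every message $\mu$ reaches every clique along a path of at most $T$ edges of the network. Map the nodes of $C_v$ to $v$, and map the source and the spare nodes to $\rho$. The path becomes a walk in $F_\mu$ from $\rho$ with at most $T$ edges. Next, at most $2T\kappa(e)$ packets cross a narrow edge $e$, so $e$ lies in at most that many solitude subgraphs. Hence $\sum_\mu w(F_\mu)\le 2T\sum_e w(e)\kappa(e)$, and a message of least weight satisfies the bound.
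\end{proof}

Now let $F$ be a subgraph of a cascade that connects $\rho$ to all final hubs. Let $d(F)$ be the average of $\dist_F(\rho,z)$ over the $N^H$ final hubs $z$. For a word $u$ with $|u|<H$, we define a rooted subtree $S_u$ of $Y$. A vertex of $Y$ belongs to $S_u$ if, in at least one copy with word $u$, the path inside that copy from the root to this vertex uses only edges of $F$. The next lemma is the central step of the paper.

\begin{lemma}\label{lem:cascade}
Draw a word $u$ by choosing its length uniformly from $\{0,\dots,H-1\}$ and its letters uniformly and independently. Then
\[
\E[w(S_u)]\le\frac{w(F)}{H}
\qquad\text{and}\qquad
\E[\miss(S_u)]\le\frac{d(F)}{hH}.
\]
\end{lemma}
\begin{proof}
Each edge $e$ of $S_u$ occurs in $F$ in some copy with word $u$, where it has weight $w(e)/N^{|u|}$. Thus $w(F)\ge\sum_{|u|<H}w(S_u)/N^{|u|}=H\cdot\E[w(S_u)]$.

For the second bound, let $V_u$ be the set of vertices whose word has $u$ as a prefix, and let $\tau(u)$ be the distance in $F$ from $\rho$ to $V_u$. This is finite because $V_u$ contains a final hub. It is zero for the empty word, and $\tau(u\omega)\ge\tau(u)$ because $V_{u\omega}\subseteq V_u$. We claim that
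\begin{equation}\label{eq:delay}
\text{if $S_u$ does not hit $\Lambda_\omega$, then }\ \tau(u\omega)\ge\tau(u)+h .
\end{equation}

Let $P$ be a shortest path in $F$ from $\rho$ to $V_{u\omega}$. Links are the only edges whose ends have different words. So the last edge of $P$ is a link from a vertex $v\in\Lambda_\omega$ of some copy $Y'$ with word $u$. Let $\calT'$ be the subtree of $\calT$ that consists of $Y'$ and everything below it. Consider the longest final segment of $P$ whose vertices all lie in $\calT'$, and let $y$ be its first vertex. No detour edge joins two vertices of $\calT$, so this segment is a path in the tree $\calT'$. It passes through $v$.

If $y$ were the root of $Y'$, the segment would contain the path of $Y'$ from its root to $v$, and $S_u$ would hit $\Lambda_\omega$. So $y$ is not the root of $Y'$. In particular $y\ne\rho$, and $P$ arrives at $y$ from outside $\calT'$. Any edge of $\calT$ that leaves $\calT'$ is incident to the root of $Y'$, so $P$ arrives along the detour of $y$. The inner vertices of a detour have degree two. Hence $P$ traverses all $h$ edges of this detour, starting at its hub. That hub has the same word as $y$, so it lies in $V_u$, and $P$ needs at least $\tau(u)$ edges to reach it. This proves~\eqref{eq:delay}.

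For a word $\omega_1\cdots\omega_H$, summing over its prefixes gives
\[
\dist_F(\rho,z_{\omega_1\cdots\omega_H})\ \ge\ \tau(\omega_1\cdots\omega_H)\ \ge\ h\cdot\bigl|\{\,0\le j<H:\ S_{\omega_1\cdots\omega_j}\text{ does not hit }\Lambda_{\omega_{j+1}}\}\bigr| .
\]
Averaging over all $N^H$ such words gives $d(F)\ge hH\cdot\E[\miss(S_u)]$.
\end{proof}

There is also a converse, which we need only for the hardness results.

\begin{lemma}\label{lem:converse}
If a rooted subtree $S$ hits all groups, then the cascade has a spanning tree of weight at most $H\cdot w(S)$ and depth at most $3h$, in which every hub has depth at most $2h$.
\end{lemma}
\begin{proof}
We select one copy $Y_u$ for each word $u$, starting with the top copy. Given $Y_u$ and a letter $\omega$, pick a vertex of $S\cap\Lambda_\omega$ in $Y_u$, and let $Y_{u\omega}$ be the copy with word $u\omega$ that is linked to it. Take the edges of $S$ in each $Y_u$ with $|u|<H$, together with all links and detours. The total weight is $\sum_{|u|<H}w(S)/N^{|u|}=H\cdot w(S)$. In this subgraph the root of $Y_u$ is within distance $h$ of $\rho$. So $z_u$ is within distance $2h$, and every vertex with word $u$ is within distance $3h$. A breadth-first search tree of the subgraph has the required properties.
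\end{proof}

\subsection{An $\Omega(\sqrt{\log n})$ Network Coding Gap}\label{subsec:gap}

\begin{theoremR}{thm:gap}
For every sufficiently large $n$, there is a broadcast instance on $n$ nodes whose network coding gap is $\Omega(\sqrt{\log n})$. The coding algorithm only forwards packets and takes XORs of them.
\end{theoremR}

What remains is to choose the groups. As in~\cite{AGHK}, we draw them at random and take a union bound over everything that a single message could do. The estimate for one random group is a variant of the analysis in~\cite{HKKSW} and of Lyons's bound on percolation in trees in terms of resistance~\cite{Lyons}. We give a direct proof, since the choices among siblings are not independent here.

\begin{theorem}\label{thm:gadget}
For every $m\ge1$, there is a ternary gadget of height $m$ with $N=3^{m+3}$ groups in which every rooted subtree $S$ satisfies
\[
\miss(S)\ \ge\ \frac34-\frac{14\,w(S)}{m^2}.
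\]
\end{theorem}
\begin{proof}
Fix a rooted subtree $S$. Draw a binary group by choosing two children of each internal vertex uniformly and independently, and let $p$ be the probability that $S$ hits it. We first show that
\begin{equation}\label{eq:one}
p\le 14\,w(S)/m^2 .
\end{equation}
We may assume that $p>0$.

For a vertex $v$, let $p(v)$ be the probability that some leaf of $Y$ that lies in $S$ can be reached from $v$ through chosen children. Then $p(v)=0$ for $v\notin S$, and $p$ is the value at the root. Let $v$ be an internal vertex whose children have the values $x_1,x_2,x_3$, and put $\sigma=x_1+x_2+x_3$. Averaging over the three pairs of children gives
\[
p(v)=\tfrac23\sigma-\tfrac13(x_1x_2+x_1x_3+x_2x_3)=\tfrac23\sigma-\tfrac16\sigma^2+\tfrac16(x_1^2+x_2^2+x_3^2).
\]
In particular, $\sigma\ge\frac32p(v)$. With $\psi(x)=x+x^2/4$, we obtain
\begin{equation}\label{eq:local}
\tfrac23\bigl(\psi(x_1)+\psi(x_2)+\psi(x_3)\bigr)=p(v)+\tfrac16\sigma^2\ \ge\ p(v)+\tfrac38p(v)^2=\psi(p(v))+\tfrac18p(v)^2 .
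\end{equation}

Let $L_i$ be the set of vertices of $S$ at depth $i$, and define
\[
c_i=(2/3)^i\,|L_i|,\qquad \Psi_i=(2/3)^i\sum_{v\in L_i}\psi(p(v)).
\]
All of these are positive because $p>0$. Note that $w(S)=c_1+\dots+c_m$. Since $\psi(x)\le\frac54x$ on $[0,1]$, we have $\Psi_i\le\frac54c_i$ and $(2/3)^i\sum_{v\in L_i}p(v)\ge\frac45\Psi_i$. Summing~\eqref{eq:local} over $L_i$ and applying the Cauchy--Schwarz inequality gives, for $0\le i<m$,
\[
\Psi_{i+1}\ \ge\ \Psi_i+\frac18\Bigl(\frac23\Bigr)^i\sum_{v\in L_i}p(v)^2\ \ge\ \Psi_i+\frac{1}{8c_i}\Bigl(\frac45\Psi_i\Bigr)^2=(1+t_i)\Psi_i,
\]
where $t_i=\frac{2\Psi_i}{25c_i}\le\frac1{10}$. Therefore
\[
\frac1{\Psi_i}-\frac1{\Psi_{i+1}}\ \ge\ \frac{t_i}{(1+t_i)\Psi_i}\ \ge\ \frac{4}{55\,c_i}.
\]
We also have $1/\Psi_m\ge 4/(5c_m)\ge4/(55c_m)$ and $p\le\Psi_0\le\Psi_1$. Summing over $i$, and using the inequality between the harmonic and arithmetic means, yields
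\[
\frac1p\ \ge\ \frac1{\Psi_1}\ \ge\ \frac4{55}\sum_{i=1}^m\frac1{c_i}\ \ge\ \frac{4\,m^2}{55\,w(S)} .
\]
This proves~\eqref{eq:one}.

Now draw $N$ binary groups independently. By Hoeffding's inequality, the probability that $S$ hits more than a $p+\frac14$ fraction of them is at most $e^{-N/8}$. The tree $Y$ has fewer than $3^{m+1}/2=N/18$ edges, so it has at most $2^{N/18}$ rooted subtrees. As $2^{N/18}e^{-N/8}<1$, some outcome satisfies the theorem for all $S$.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $m=\lfloor\frac12\sqrt{\log n}\rfloor$, and take the instance of the gadget from Theorem~\ref{thm:gadget}. Without spare nodes it has at most $2^{4m^2}\le n$ nodes (see Appendix~\ref{app:size}). Add spare nodes until there are exactly $n$.

There are $N^j$ words of length $j$, and each of them has $2^{mj}$ copies. Each copy with $j<m$ has $3^i$ edges whose lower end has depth $i$. So
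\[
\sum_{e\text{ narrow}}w(e)\kappa(e)=\sum_{j=0}^{m-1}N^j2^{mj}\sum_{i=1}^m3^i\cdot\frac{(2/3)^i}{N^j}\cdot\frac{K}{2^{mj+i}}=m^2K .
\]
Suppose that a routing algorithm finishes in $T$ rounds. Since $k=hK$, Lemma~\ref{lem:charge} gives a subgraph $F$ of the cascade with $d(F)\le T$ and $w(F)\le 2Tm^2/h$. Apply Lemma~\ref{lem:cascade} with $H=m$, and apply Theorem~\ref{thm:gadget} to each $S_u$. We get
\[
\frac{T}{hm}\ \ge\ \E[\miss(S_u)]\ \ge\ \frac34-\frac{14}{m^2}\,\E[w(S_u)]\ \ge\ \frac34-\frac{28\,T}{hm}.
\]
Hence $T^R\ge hm/39$. By Theorem~\ref{thm:NC}, $T^{NC}\le6h$, so the gap is at least $m/234$.
\end{proof}

\subsection{Hardness of Light and Shallow Trees}\label{subsec:hardness}
Finding a lightest rooted subtree that hits all groups of a gadget is the \emph{group Steiner tree} problem on trees. We write $\OPT$ for its optimum and $n_0$ for the size of the input. The cascade with $H$ stages has $n_0^{O(H)}$ vertices and can be built in time $n_0^{O(H)}$. We use two known results.

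\begin{theorem}[Trevisan~\cite{Trevisan}]\label{thm:trevisan}
There is a constant $c$ such that, for every sufficiently large constant $\Delta$, unweighted set cover with sets of size at most $\Delta$ is NP-hard to approximate within $\ln\Delta-c\ln\ln\Delta$.
\end{theorem}

\begin{theorem}[Halperin and Krauthgamer~\cite{HK}]\label{thm:HK}
Let $\epsilon>0$. Unless $\QP$, no quasi-polynomial-time algorithm approximates group Steiner tree on trees within $\log^{2-\epsilon}n_0$.\footnote{The proof in~\cite{HK} is a randomized gap reduction that runs in quasi-polynomial time. It therefore excludes quasi-polynomial-time algorithms as well as polynomial-time ones.}
\end{theorem}

The following lemma turns an algorithm for any of our tree problems into an algorithm that hits most groups cheaply. In it, $\alpha$ and $\beta$ are the guarantees on graphs of the size of the cascade.

\begin{lemma}\label{lem:reduction}
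Suppose that we have a polynomial-time $(\alpha,\beta)$-approximation for bounded-depth or bounded-diameter spanning tree. Alternatively, suppose that we have a polynomial-time $\beta$-approximation for Cost-Distance, and put $\alpha=\beta$. Then, given a gadget and $H\ge1$, we can find in time $n_0^{O(H)}$ a rooted subtree $S$ with $\miss(S)\le12\alpha/H$ and $w(S)\le12\beta\cdot\OPT$.
\end{lemma}
\begin{proof}
The case $\OPT=0$ can be solved directly, so assume that $\OPT>0$. We first compute a short list of subgraphs of the cascade, one of which satisfies
\begin{equation}\label{eq:good}
d(F)\le6\alpha h\qquad\text{and}\qquad w(F)\le6\beta H\cdot\OPT .
\end{equation}

For the spanning tree problems, run the algorithm with depth bound $3h$ or diameter bound $6h$. By Lemma~\ref{lem:converse}, there is a feasible tree of weight at most $H\cdot\OPT$. The output therefore satisfies~\eqref{eq:good}.

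For Cost-Distance, let $W_0$ be the maximum, over all groups, of the weight of a lightest path from the root to the group. Then $W_0\le\OPT\le NW_0$. Try $W=2^iW_0$ for all $0\le i\le\lceil\log N\rceil$. One of these values satisfies $\OPT\le W\le2\,\OPT$. Let the terminals be the final hubs, each with demand $HW/(hN^H)$, so that the objective is $w(F)+(HW/h)\,d(F)$. For the right value of $W$, Lemma~\ref{lem:converse} shows that the optimum is at most $3HW$. So the output has $w(F)\le3\beta HW$ and $d(F)\le3\beta h$, which implies~\eqref{eq:good}.

Let $F$ satisfy~\eqref{eq:good}. By Lemma~\ref{lem:cascade} and Markov's inequality, each of the events $\miss(S_u)>12\alpha/H$ and $w(S_u)>12\beta\cdot\OPT$ has probability less than $1/2$. Hence some word $u$ avoids both. We compute all the subtrees $S_u$ for all subgraphs in the list, and we return a lightest one among those with $\miss(S_u)\le12\alpha/H$.
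\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bicriteria}(a)]
Suppose that $\alpha$ and $\beta$ are constants. Choose a constant $\Delta$ for which the factor in Theorem~\ref{thm:trevisan} exceeds $12\beta+1$. View a set cover instance with $N$ elements and sets of size at most $\Delta$ as a gadget. The tree is a star with one edge of weight one for each set, and the group of an element consists of the leaves of the sets that contain it. Note that $N\le\Delta\cdot\OPT$.

Apply Lemma~\ref{lem:reduction} with the constant $H=\lceil12\alpha\Delta\rceil$. In polynomial time we find at most $12\beta\cdot\OPT$ sets that cover all but at most $N/\Delta\le\OPT$ elements. Adding one set for each remaining element gives a $(12\beta+1)$-approximation. Hence $\mathrm{P}=\mathrm{NP}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:bicriteria}(b) and~\ref{thm:costdist}]
For Theorem~\ref{thm:costdist}, we may assume that $\epsilon\le1/2$, and we put $a=b=1/2-\epsilon$. In both cases $a+b<1$, so we can fix $a'$ with $a<a'<1-b$. Given a group Steiner instance of size $n_0$, let
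\[
H=\bigl\lceil(\log n_0)^{a'/(1-a')}\bigr\rceil .
\]
The logarithm of the size of the cascade is $O(H\log n_0)=O((\log n_0)^{1/(1-a')})$. On the cascade, the assumed algorithm therefore has the guarantees
\[
\alpha=O\bigl((\log n_0)^{a/(1-a')}\bigr)=o(H)\qquad\text{and}\qquad\beta=O\bigl((\log n_0)^{1-\delta}\bigr),
\]
where $\delta=1-b/(1-a')>0$. For large $n_0$, Lemma~\ref{lem:reduction} finds in quasi-polynomial time a rooted subtree of weight at most $12\beta\cdot\OPT$ that hits at least half of the groups.

Delete the groups that were hit and repeat with the same $H$. This increases neither the size of the instance nor its optimum. After at most $\log N+1$ repetitions, the union of the subtrees hits all groups and has weight $O(\log^{2-\delta}n_0)\cdot\OPT$. By Theorem~\ref{thm:HK}, applied with $\delta/2$ in place of its $\epsilon$, we get $\QP$.
\end{proof}

\section{Open Questions}
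The main question left is the exponent of the gap. Our construction spends $\Theta(m)$ bits of $\log n$ on each of $m$ stages, which is where the square root comes from. It would be interesting to know whether a smaller gadget can do the same job, or whether routing can always come within a factor of $o(\log n)$ of coding. The same question arises for Cost-Distance, where the best achievable ratio now lies between $\log^{1/2-\epsilon}n$ and $O(\log n)$. Finally, our networks have large degrees, and our instances have a number of messages that is polynomial in $n$. We do not know how large the gap can be when there are only polylogarithmically many messages.

\appendix
\section{Appendix}

\subsection{Missing Details of Section~\ref{sec:setup}}\label{app:setup}
Theorem~\ref{thm:gap} also holds in two variants of the model.

Suppose first that an edge can be used in only one direction per round. The routing lower bound still applies. The coding algorithm can simulate each of its rounds by two, one for each direction of each edge, so the gap shrinks by at most a factor of two.

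Suppose next that every edge carries $\ell$ packets per round in each direction. Use $k=\ell hK$ messages. The coding algorithm runs $\ell$ times in parallel. In Lemma~\ref{lem:charge}, both $k$ and the number of packets that can cross an edge are multiplied by $\ell$, so the bound on $w(F)$ is unchanged.

\subsection{Missing Details of Section~\ref{subsec:gap}}\label{app:size}
We count the nodes of the instance. A copy whose word has length less than $m$ has $N2^m=27\cdot6^m$ links below it, so there are at most $2(27\cdot6^m)^m$ copies. Each has fewer than $3^{m+1}$ vertices. Every vertex of $\calT$ accounts for at most $h+1$ vertices of the cascade, namely those on its detour. Every vertex of the cascade becomes $K=2^{m^2}$ nodes. Including the source, the number of nodes is at most
\[
1+2^{m^2}\cdot(h+1)\cdot3^{m+1}\cdot2(27\cdot6^m)^m=12^{m^2}\cdot2^{O(m)},
\]
which is at most $2^{4m^2}$ for all large $m$.

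\end{document}
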